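\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\bC}{\mathbf C}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\alt}{\mathfrak A}
\newcommand{\sym}{\mathfrak S}
\newcommand{\wS}{\widetilde S}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem*{conjA}{Conjecture A}
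\newtheorem*{conjB}{Conjecture B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corE}{Corollary E}

\begin{document}

\title[Common characters of principal blocks]{Common Characters of Principal Blocks for two Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two conjectures of Navarro, Rizo and Schaeffer Fry on the height zero characters in the principal blocks of a finite group for two different primes. We also obtain the trivial intersection conjecture of Liu, Willems, Xiong and Zhang.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $p$ and $q$ be different primes. The principal blocks $B_p(G)$ and $B_q(G)$ always share the trivial character. It is natural to ask what happens when they share nothing else, and what happens when they share everything.

The second question goes back to Navarro and Willems \cite{NW}. It was shown in \cite{BNOT} that the two blocks have the same characters only if neither prime divides $|G|$. The first question was studied by Bessenrodt and Zhang \cite{BZ}. Later, Liu, Willems, Xiong and Zhang \cite{LWXZ} conjectured that $G$ has a nilpotent Hall $\{p,q\}$-subgroup whenever $\Irr(B_p(G))\cap\Irr(B_q(G))=\{1_G\}$.

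Navarro, Rizo and Schaeffer Fry \cite{NRS1} predicted that, in both problems, it is enough to look at the set $\Irr_{p'}(B_p(G))$ of characters in $B_p(G)$ of degree prime to $p$.

\begin{conjA}
If $\Irr_{p'}(B_p(G))\cap\Irr_{q'}(B_q(G))=\{1_G\}$, then $[P,Q]=1$ for some $P\in\Syl_p(G)$ and $Q\in\Syl_q(G)$.
\end{conjA}

\begin{conjB}
If $pq$ divides $|G|$, then $\Irr_{p'}(B_p(G))\neq\Irr_{q'}(B_q(G))$.
\end{conjB}

In \cite{NRS1}, Conjecture A is reduced to almost simple groups and proved when one of the primes is $2$. Bartelt \cite{Ba} proved it for almost simple groups with alternating socle, and for the simple classical groups of types $A$, $B$ and $C$ in characteristic different from $p$ and $q$. For two odd primes, these papers leave open both Conjecture A and the weaker conjecture of \cite{LWXZ}. Our main result settles both.

\begin{thmC}
Conjecture A is true for all finite groups and all pairs of primes.
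\end{thmC}

Conjecture B is proved in \cite{NRS1} for groups that are $p$-solvable and $q$-solvable. The results of \cite{NRS2} give it for simple groups, and show that in general it would follow from a third conjecture, \cite[Conjecture C]{NRS1}. We prove it unconditionally.

\begin{thmD}
Conjecture B is true for all finite groups and all pairs of primes.
\end{thmD}

Theorem C has the following consequences. Part (b) was conjectured by Giannelli, Mart\'inez and Vallejo \cite[Section 3]{GMV26}, who proved it when one of the primes is $2$.

\begin{corE}
\begin{enumerate}[(a)]
\item If $B_p(G)$ and $B_q(G)$ share a nontrivial irreducible character, then they share a nontrivial one of degree prime to $pq$.
\item If $p$ divides $|G|$, then $B_p(G)$ contains a nontrivial irreducible character of degree prime to $pq$.
\end{enumerate}
\end{corE}

The obstacle to Conjecture A for odd primes is explained in \cite[Remark 3.11]{NRS1}. A character in both principal blocks of a simple group may have one extension in $B_p(A)$ and a different one in $B_q(A)$, where $A$ is the almost simple group under consideration. We avoid comparing extensions by proving that, for every $q$-element $h$ of any finite group $G$,
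\[
\sum_{\chi\in\Irr(B_p(G))\cap\Irr(B_q(G))}\chi(1)\chi(h)\equiv 0 \pmod{|G:\bC_G(h)|_p}.
\]
If $p$ divides the class size of $h$, this yields a nontrivial common character of $p'$-degree that does not vanish at $h$. We then choose $h$ so that nonvanishing at $h$ forces $q'$-degree.

We prove the congruence in Section \ref{sec:cong}, Theorem C and Corollary E in Section \ref{sec:simple}, and Theorem D in Section \ref{sec:B}. Both theorems depend on the Classification of Finite Simple Groups. We do not treat the third conjecture of \cite{NRS1}, nor the Galois refinements suggested there. Results of \cite{NRS1,NRS2} are numbered as in the arXiv versions.

\section{A congruence for two primes}\label{sec:cong}

Throughout, $\pi=\{p,q\}$, and we write
\begin{gather*}
\cX_p(G)=\Irr_{p'}(B_p(G)),\qquad \cI(G)=\Irr(B_p(G))\cap\Irr(B_q(G)),\\
\cI_0(G)=\cX_p(G)\cap\cX_q(G).
\end{gather*}
An element of $G$ is \emph{$p$-central} if its class size is prime to $p$. We fix a maximal ideal $\mathfrak p$ containing $p$ in the ring of algebraic integers.

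If $M\lhd G$, then the characters of $M$ lying under a character in $B_p(G)$ belong to $B_p(M)$. Also $\Irr(B_p(G/M))\subseteq\Irr(B_p(G))$, with equality if $M$ is a $p'$-group \cite[Chapter 9]{Na}. We use these facts freely.

\begin{thm}\label{cong}
Let $h\in G$ be a $q$-element. Then $\sum_{\chi\in\cI(G)}\chi(1)\chi(h)$ is divisible by $|G:\bC_G(h)|_p$ in the ring of algebraic integers.
\end{thm}

\begin{proof}
Let $f=\sum_{\chi\in\Irr(B_q(G))}\chi(h)\chi$. By block orthogonality \cite[Corollary 5.11]{Na}, we have $f(g)=0$ unless the $q$-part $g_q$ of $g$ is conjugate to $h^{-1}$. Since $\bC_G(g)\leq\bC_G(g_q)$, every class on which $f$ is nonzero has size divisible by $|G:\bC_G(h)|$.

Let $b=\sum_g a_gg$ be the block idempotent of $B_p(G)$. The $a_g$ are constant on classes. They are rational, because $\Irr(B_p(G))$ is Galois stable, and they are $p$-integral by Osima's theorem \cite[Corollary 3.8]{Na}. Now $\chi(b)=\chi(1)$ if $\chi$ lies in $B_p(G)$, and $\chi(b)=0$ otherwise. Hence
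\[
\sum_{\chi\in\cI(G)}\chi(1)\chi(h)=f(b)=\sum_K|K|\,a_{g_K}f(g_K),
\]
where $K$ runs over the classes of $G$ and $g_K\in K$. So $f(b)/|G:\bC_G(h)|_p$ becomes an algebraic integer on multiplication by a suitable $p'$-number. It also becomes one on multiplication by a power of $p$, and the result follows.
\end{proof}

\begin{cor}\label{key}
If the $q$-element $h\in G$ is not $p$-central, then there is $1_G\neq\chi\in\cI(G)$ with $p\nmid\chi(1)$ and $\chi(h)\neq0$.
\end{cor}

\begin{proof}
Otherwise the sum in Theorem \ref{cong} is congruent to $1$ modulo $p$.
\end{proof}

We combine this with the following known results.

\begin{thm}\label{known}
Let $G$ be a finite group.
\begin{enumerate}[(a)]
\item {\rm\cite[Theorem A]{BFM}} $G$ has a nilpotent Hall $\pi$-subgroup if and only if all $q$-elements are $p$-central and all $p$-elements are $q$-central.
\item {\rm\cite{KM}} If $G$ has abelian Sylow $q$-subgroups, then all characters in $\Irr(B_q(G))$ have $q'$-degree.
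\item {\rm\cite[Theorem 4.1]{MN}} If $G$ has a nilpotent Hall $\pi$-subgroup, then all characters in $\Irr(B_p(G))$ have $q'$-degree.
\end{enumerate}
\end{thm}

Part (a) of the next result is the conjecture of \cite{LWXZ}.

\begin{cor}\label{abelian}
\begin{enumerate}[(a)]
\item If $\cI(G)=\{1_G\}$, then $G$ has a nilpotent Hall $\pi$-subgroup.
\item If $G$ has abelian Sylow $q$-subgroups and some $q$-element is not $p$-central, then $\cI_0(G)\neq\{1_G\}$.
\item Conjecture A holds for $G$ if its Sylow $p$- and $q$-subgroups are abelian.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) follows from Corollary \ref{key}, applied to both orderings of the primes, and Theorem \ref{known}(a). Part (b) follows from Corollary \ref{key} and Theorem \ref{known}(b). Part (c) follows from (b) and Theorem \ref{known}(a).
\end{proof}

We end the section with two elementary lemmas.

\begin{lem}\label{crit}
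Let $\chi\in\Irr(G)$ have $p'$-degree. Then $\chi\in\cX_p(G)$ if and only if $\chi(g)\equiv\chi(1)\pmod{\mathfrak p}$ for every $p$-central $p'$-element $g$.
\end{lem}

\begin{proof}
The character $\chi$ lies in $B_p(G)$ if and only if $|g^G|\chi(g)/\chi(1)\equiv|g^G|$ for all $g\in G$. This is automatic if $g$ is not $p$-central. If $g$ is $p$-central, then so is $g_{p'}$, and $\chi(g)\equiv\chi(g_{p'})$.
\end{proof}

\begin{lem}\label{count}
If $p$ divides $|G|$, then every $p$-group of automorphisms of $G$ fixes a nontrivial member of $\cX_p(G)$.
\end{lem}

\begin{proof}
Let $g\neq1$ be a $p$-element. Summing over $\Irr(B_p(G))$, block orthogonality gives $0=\sum\chi(1)\chi(g)\equiv\sum\chi(1)^2\pmod{\mathfrak p}$. Only the fixed characters of $p'$-degree contribute modulo $p$, and $1_G$ contributes $1$.
\end{proof}

\section{Almost Simple Groups}\label{sec:simple}

In this section we prove Theorem C. We work under the following hypothesis.

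\begin{hyp}\label{hyp}
The group $A$ is almost simple with socle $S$ of order divisible by $pq$, and $A=S\bC_A(P)=S\bC_A(Q)$ for $P\in\Syl_p(S)$ and $Q\in\Syl_q(S)$.
\end{hyp}

The following is contained in Theorem 2.7, Proposition 3.4, Lemma 3.5 and Proposition 3.10 of \cite{NRS1}.

\begin{thm}[Navarro--Rizo--Schaeffer Fry]\label{NRS}
Conjecture A holds for the primes $p,q$ if it holds for all groups $A$ satisfying Hypothesis \ref{hyp}. It holds for such a group if $S$ is sporadic or the Tits group, or if $S$ is of Lie type in characteristic $\ell$ and $\pi\cap\{2,\ell\}\neq\emptyset$.
\end{thm}

\begin{lem}\label{AD}
Assume Hypothesis \ref{hyp} and let $t\in\pi$ be odd. Then $A/S$ is a $t'$-group, and restriction is a bijection $\Irr(B_t(A))\to\Irr(B_t(S))$.
\end{lem}

\begin{proof}
The first claim follows from Gross's theorem \cite[Theorem A]{Gr}. The second is then the Alperin--Dade theorem \cite{Al,Da}.
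\end{proof}

\subsection{Groups of Lie type}

In this subsection we assume Hypothesis \ref{hyp}, that $S$ is of Lie type in characteristic $\ell$ and not the Tits group, and that $\pi\cap\{2,\ell\}=\emptyset$. By Lemma \ref{AD}, $P$ and $Q$ are Sylow subgroups of $A$.

\begin{lem}\label{ree}
Conjecture A holds for $A$ if $S$ is a Suzuki or Ree group.
\end{lem}

\begin{proof}
Both $P$ and $Q$ are abelian, so that Corollary \ref{abelian}(c) applies, unless $S={}^2F_4(r)$ and, say, $p=3$. In that case $Q$ is abelian, and $P\leq\bC_S(g)\cong\operatorname{SU}_3(r)$ for some $g$ of order $3$ (see \cite{Ma}). The group $P$ contains $g$ and is irreducible on the natural module of $\operatorname{SU}_3(r)$. So $\bC_S(P)=\langle g\rangle$, and Corollary \ref{abelian}(b) applies.
\end{proof}

From now on we have $S\leq\wS=\bG^F\lhd\Aut(S)$, where $\bG$ is simple of adjoint type and $F$ is a Frobenius endomorphism defining an $\mathbb F_r$-structure. For $t\in\pi$, let $e_t$ be the order of $r$ modulo $t$. Then $t$ divides the cyclotomic value $\Phi_d(r)$ if and only if $d=e_tt^i$ for some $i\geq0$.

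We need the following facts about a connected reductive group $\bH$ defined over $\mathbb F_r$. See \cite{MT} for order polynomials and Sylow $\Phi_d$-tori.

\begin{enumerate}[(U1)]
\item Every character in $B_t(\bH^F)$ lies in a Lusztig series indexed by a $t$-element \cite[Theorem 9.12]{CE04}. So $\cI(\bH^F)$ consists of unipotent characters. The unipotent characters of $\wS$ restrict to distinct irreducible characters of $S$.
\item A unipotent character $\psi$ has degree $D_\psi(r)$, where the polynomial $D_\psi(x)$ divides the order polynomial $|\bH|$. It is a product of a power of $x$ and cyclotomic polynomials, divided by a positive integer. We call the multiplicity of $\Phi_d$ in $|\bH|/D_\psi$ the \emph{$d$-defect} of $\psi$.
\item If $\bL$ is a $d$-split Levi subgroup and $\lambda\in\Irr(\bL^F)$ is unipotent, then every constituent of $R_\bL^\bH(\lambda)$ has the same $d$-defect as $\lambda$. This follows from $d$-Harish-Chandra theory and its degree formula; see \cite[Theorems 3.2 and 5.24]{BMM} or \cite[Section 4.6]{GM}.
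\item If $h\in\bH^F$ is semisimple and $\bC^\circ_\bH(h)$ lies in an $F$-stable Levi subgroup $\bL$, then $\psi(h)={}^*\!R_\bL^\bH(\psi)(h)$. This is a special case of the character formula \cite[Proposition 12.2]{DM}.
\item If $h$ is a $t$-element, then $\bC_\bH(h)/\bC^\circ_\bH(h)$ is a $t$-group. If $t$ is good for $\bH$, then $\bC_\bH^\circ(h)$ is a Levi subgroup \cite[Proposition 13.16]{CE04}.
\end{enumerate}

We call a $q$-element $h\in\wS$ a \emph{test element} if every unipotent character in $B_q(\wS)$ that is nonzero at $h$ has $q'$-degree. If $\wS$ has abelian Sylow $q$-subgroups, then every $q$-element is a test element, by Theorem \ref{known}(b).

\begin{lem}\label{test}
If some $q$-element $h\in\wS$ is a test element and is not $p$-central in $\wS$, then $\cI_0(A)\neq\{1_A\}$.
\end{lem}

\begin{proof}
Let $A_1=S\bC_{\Aut(S)}(P)\cap S\bC_{\Aut(S)}(Q)$. This group contains $A$, satisfies Hypothesis \ref{hyp}, and is normal in $\Aut(S)$ by the Frattini argument. Put $H=A_1\wS$. Since $\wS\lhd H$, the element $h$ is not $p$-central in $H$. Corollary \ref{key} gives $1_H\neq\chi\in\cI(H)$ of $p'$-degree with $\chi(h)\neq0$.

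Choose $\psi\in\Irr(\wS)$ under $\chi$ with $\psi(h)\neq0$. Then $\psi$ has $p'$-degree and lies in $\cI(\wS)$. It is unipotent by (U1), so it also has $q'$-degree, and $\theta=\psi_S$ is irreducible. Choose $\eta\in\Irr(A_1)$ under $\chi$ and over $\theta$. Then $\eta\in\cI(A_1)$, and $\eta_S=\theta$ by Lemma \ref{AD}.

If $\theta=1_S$, then $\psi$ and $\eta$ are trivial, by (U1) and Lemma \ref{AD}. Then the kernel of $\chi$ contains both $\wS$ and $A_1$, which is impossible. So $\eta_A$ is a nontrivial irreducible character of $\pi'$-degree. For $t\in\pi$, every $t$-central element of $A$ is $t$-central in $A_1$, because $|A_1:A|$ is prime to $t$. Thus $\eta_A\in\cI_0(A)$ by Lemma \ref{crit}.
\end{proof}

\begin{lem}\label{vanish}
Let $h\in\bH^F$ be semisimple, and let $\bL\geq\bC_\bH^\circ(h)$ be a $d$-split Levi subgroup containing a Sylow $\Phi_d$-torus of $\bH$. Suppose that $\Phi_d\nmid D_\lambda$ for all unipotent $\lambda\in\Irr(\bL^F)$. Then $\Phi_d\nmid D_\psi$ for all unipotent $\psi\in\Irr(\bH^F)$ with $\psi(h)\neq0$.
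\end{lem}

\begin{proof}
By (U4), $\psi$ is a constituent of $R_\bL^\bH(\lambda)$ for some unipotent $\lambda$. By (U3), the $d$-defect of $\psi$ is the multiplicity of $\Phi_d$ in $|\bL|$, which equals its multiplicity in $|\bH|$.
\end{proof}

Our test elements for classical groups are modelled on the permutations of $q$-adic cycle type used in \cite{MNO}.

\begin{prop}\label{classical}
Conjecture A holds for $A$ if $S$ is a classical group.
\end{prop}

\begin{proof}
Let $\bH$ be the appropriate connected group among $\GL_n$, $\operatorname{Sp}_{2n}$, $\operatorname{SO}_{2n+1}$ (with $\ell$ odd) and $\operatorname{SO}_{2n}$. Let $N$ be the dimension of its natural module. The natural map $\bH^F\to\wS$ has central kernel and normal image, and unipotent characters pull back to unipotent characters. A $q$-element that centralizes a $p$-subgroup modulo the center centralizes it. So a $q$-element of $\bH^F$ whose image is $p$-central in $\wS$ is $p$-central in $\bH^F$. We may therefore check the conditions of Lemma \ref{test} in $\bH^F$.

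\smallskip
\textit{Step 1. Notation.}
Put $\epsilon=-1$ if $S$ is unitary, and $\epsilon=1$ otherwise. By the \emph{orbit} of an eigenvalue we mean its orbit under $\zeta\mapsto\zeta^{\epsilon r}$ in type $A$, and under $\zeta\mapsto\zeta^r$ and $\zeta\mapsto\zeta^{-1}$ in the other types.

Let $t\in\pi$, and let $\delta_t$ be the orbit length of a primitive $t$th root of unity. If $t^c$ is the $t$-part of $r^{t-1}-1$, then roots of unity of order $t^{c+i}$ have orbit length $\delta_tt^i$. Let $m_t\geq1$ be the multiplicity of $\Phi_{e_t}$ in $|\bH|$. The order formulas show that $\Phi_{e_tt^i}$ has multiplicity $\lfloor m_t/t^i\rfloor$, and that $m_t\delta_t\leq N\leq(m_t+1)\delta_t$.

If $t^i\leq m_t$, then $N_{t,i}:=\delta_tt^i\lfloor m_t/t^i\rfloor$ satisfies $N-N_{t,i}\leq\delta_tt^i\leq N_{t,i}$. Hence
\begin{equation}\label{half}
N_{t,i}\geq N/2,\quad\text{with equality only if }\delta_tt^i=N/2.
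\end{equation}

In type $A$, let $u_t(x)=(\epsilon x)^{\delta_t}$. In the other types, let $u_t(x)=x^{e_t}$ if $e_t$ is odd, and $u_t(x)=-x^{e_t/2}$ if $e_t$ is even. In all cases $u_t$ takes the value $1$ at a primitive complex $e_t$th root of unity. With the convention $\GL_m(-s)=\operatorname{GU}_m(s)$, the group $\bH^F$ has the usual field extension subgroup $\GL_{m_t}(u_t(r))$. A diagonal entry $\zeta$ of an element of this subgroup contributes $\delta_t$ eigenvalues on the natural module. If $\zeta$ has order $t$, these form one orbit.

Let $j_t$ be maximal with $t^{j_t}\leq m_t$. If $j_p=j_q=0$, then $P$ and $Q$ are abelian, and Corollary \ref{abelian}(c) applies. Otherwise we cannot have both $\delta_qq^{j_q}\mid\delta_p$ and $\delta_pp^{j_p}\mid\delta_q$. By symmetry, we may assume that
\begin{equation}\label{ndiv}
\delta_qq^{j}\nmid\delta_p,\quad\text{where }j=j_q.
\end{equation}

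Write $m_q=\sum_{i=0}^ja_iq^i$ with $0\leq a_i<q$. Taking $t=q$ in the definition of $c$, choose $\zeta_i$ of order $q^{c+i}$ with $\zeta_{i+1}^q=\zeta_i$. Let $h$ be the central element $(\zeta_0,\ldots,\zeta_j)$ of
\[
\prod_{i=0}^j\GL_{a_i}\big(u_q(r)^{q^i}\big)\leq\GL_{m_q}(u_q(r))\leq\bH^F.
\]
Each member of the orbit of $\zeta_i$ is an eigenvalue of $h$ of multiplicity $a_i$, and all other eigenvalues are $1$.

\smallskip
\textit{Step 2. The image of $h$ is a test element.}
Let $\psi$ be unipotent with $\psi(h)\neq0$, and let $d=e_qq^i$. By (U2), it suffices to show that $\Phi_d\nmid D_\psi$. This is clear if $i>j$, so assume that $i\leq j$.

Define $h_i$ by replacing the component $\zeta_k$ of $h$ with $\zeta_i$ for $k\geq i$, and with $1$ for $k<i$. The eigenspaces of $h_i$ are sums of eigenspaces of $h$, so $\bC_\bH^\circ(h)\leq\bL:=\bC^\circ_\bH(h_i)$. The group $\bL$ is a $d$-split Levi subgroup (see \cite[Section 3.5]{GM}), with
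\[
\bL^F=\GL_w\big(u_q(r)^{q^i}\big)\times\bH_0^F,\qquad w=\lfloor m_q/q^i\rfloor.
\]
Here $\bH_0$ is the classical group on the fixed space of $h_i$. The first factor contributes $\Phi_d^w$ to $|\bL|$. So $\bL$ contains a Sylow $\Phi_d$-torus of $\bH$, and $\Phi_d\nmid|\bH_0|$.

The unipotent degree polynomials of the first factor are $\pm D_\mu(u_q(x)^{q^i})$, where $D_\mu$ is the degree polynomial for $\GL_w$ attached to a partition $\mu$ of $w$. At a primitive $d$th root of unity this takes the value $\pm D_\mu(1)$. Since $D_\mu(1)$ is a character degree of $\sym_w$, it is nonzero. Now Lemma \ref{vanish} applies.

\smallskip
\textit{Step 3. The element $h$ is not $p$-central.}
For $1\leq k\leq m_p$, let $g_k\in\GL_{m_p}(u_p(r))$ be a diagonal element of order $p$ whose only nontrivial entry is the $k$th. Suppose that $h$ is $p$-central. After conjugation, it commutes with every $g_k$.

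The pairs $(\alpha,\beta)$ of simultaneous eigenvalues of $g_k$ and $h$ are permuted by the maps that define orbits. If $\alpha\neq1$, then $\alpha$ has multiplicity one, so it determines $\beta$. Hence the orbit length of $\beta$ divides $\delta_p$. Letting $k$ vary, we find at least $m_p\delta_p=N_{p,0}$ eigenvalues of $h$, counted with multiplicity, whose orbit length divides $\delta_p$.

On the other hand, $h$ has $N_{q,j}$ eigenvalues in the orbit of $\zeta_j$, which has length $\delta_qq^j$. By \eqref{ndiv}, we get $N_{p,0}+N_{q,j}\leq N$. Then \eqref{half} gives $\delta_p=N/2=\delta_qq^j$, contrary to \eqref{ndiv}. So $h$ is not $p$-central, and Lemma \ref{test} completes the proof.
\end{proof}

\begin{prop}\label{exceptional}
Conjecture A holds for $A$ if $S$ is of type $G_2$, ${}^3D_4$, $F_4$, $E_6^{\pm}$, $E_7$ or $E_8$.
\end{prop}

\begin{proof}
Call $t\in\pi$ \emph{small} if $\Phi_{e_tt^i}$ divides $|\bG|$ for some $i\geq1$. If $t$ is not small, then a Sylow $t$-subgroup of $\wS$ lies in a torus and is abelian. By Corollary \ref{abelian}(c), we may assume that some $t\in\pi$ is small. By the order formulas, $t=3$, or $t=5$ and $S=E_8(r)$, or $r\equiv\epsilon\pmod t$ for a sign $\epsilon$ and $(S,t)$ appears in the following table.
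\[
\begin{array}{c|cccc}
(S,t)&(E_6^\epsilon,5)&(E_7,5)&(E_7,7)&(E_8,7)\\ \hline
|\bL|&\Phi_1^2\Phi_2\Phi_5&\Phi_1^3\Phi_2\Phi_3\Phi_5&\Phi_1\Phi_7&\Phi_1^2\Phi_2\Phi_7
\end{array}
\]
In these four cases $\Phi_d$ divides $|\bG|$ exactly once, where $d=e_tt$, and $\bL$ denotes the centralizer of a Sylow $\Phi_d$-torus. Its roots are those orthogonal to a subsystem $A_{t-1}$. They form a system of type $A_1$, $A_2$, $\emptyset$, $A_1$, respectively. The table gives $|\bL|$ as a polynomial in $\epsilon x$, up to sign and a power of $x$.

\smallskip
\emph{Case I: one of the primes, say $q$, is small and appears in the table.}
Let $e=e_q$ and $d=eq$. A subsystem subgroup of type $A_q$ gives a homomorphism $\SL^\epsilon_{q+1}(r)\to\wS$ with central kernel. As $\SL^\epsilon_{q+1}(r)$ has a cyclic subgroup of order $r^q-\epsilon$, there is $h\in\wS$ of order $q\cdot(r-\epsilon)_q$.

The prime $q$ is good, so $\bM=\bC^\circ_\bG(h)$ is a Levi subgroup. Its center is a torus, since $\bG$ is adjoint. If $\Phi_d$ did not divide $|\bZ(\bM)|$, then $h$ would lie in a $\Phi_e$-torus, and its order would divide $r-\epsilon$. So $\bZ(\bM)$ contains a Sylow $\Phi_d$-torus of $\bG$, and we may assume that $\bM\leq\bL$.

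Let $\psi$ be a unipotent character in $B_q(\wS)$ with $\psi(h)\neq0$. The order polynomial of $[\bL,\bL]$ is prime to $\Phi_d$, so $\Phi_d\nmid D_\psi$ by Lemma \ref{vanish}. As $q\geq5$ is good, $\psi$ lies in the same $e$-Harish-Chandra series as the trivial character, by the main theorem of \cite{CE94}. So $\Phi_e\nmid D_\psi$ by (U3). Thus $h$ is a test element.

The table shows that every cyclotomic factor of $|\bG|$ other than $\Phi_d$ divides $|\bG|/|\bL|$. If $e_p\neq d$, then $p$ divides $|\wS:\bL^F|$. Then $h$ is not $p$-central, by (U5), and Lemma \ref{test} applies.

If $e_p=d$, then $p$ is good and not small. Let $g\neq1$ be a $p$-element of $\wS$. It lies in the torus $\bZ(\bC^\circ_\bG(g))$, which therefore contains a Sylow $\Phi_d$-torus. So $\bC^\circ_\bG(g)$ lies in an $\wS$-conjugate of $\bL$. Since $\Phi_e(r)$ divides $|\wS:\bL^F|$, the element $g$ is not $q$-central. Now Lemma \ref{test} applies with the primes interchanged.

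\smallskip
\emph{Case II: $q$ is not small, and either $p=3$, or $p=5$ and $S=E_8(r)$.}
Every $q$-element is a test element. So we assume that all $q$-elements of $\wS$ are $p$-central and derive a contradiction. Let $e=e_p$. By (U5), the connected centralizer of every $q$-element contains a Sylow $\Phi_e$-torus $\bT_e$ and a Sylow $\Phi_{ep}$-torus $\bT_{ep}$ of $\bG$. In particular, $q$ divides both $|\bC_\bG(\bT_e)^F|$ and $|\bC_\bG(\bT_{ep})^F|$.

Put $\epsilon=-1$ if $e=2$, and $\epsilon=1$ otherwise. The two centralizers are maximal tori. Up to sign, their orders are the following polynomials evaluated at $z=\epsilon r$ (see \cite{BMM}).
\[
\begin{array}{c|c|c|c}
S&p&\bC_\bG(\bT_e)&\bC_\bG(\bT_{ep})\\ \hline
G_2,\ F_4,\ E_6^\epsilon,\ E_8\ (\text{of rank }2n)&3&\Phi_1^{2n}&\Phi_3^n\\
E_6^{-\epsilon}&3&\Phi_1^4\Phi_2^2&\Phi_3^2\Phi_6\\
{}^3D_4&3&\Phi_1^2\Phi_3&\Phi_3^2\\
E_7&3&\Phi_1^7&\Phi_1\Phi_3^3\\
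E_8\ (e\leq2)&5&\Phi_1^8&\Phi_5^2\\
E_8\ (e=4)&5&\Phi_4^4&\Phi_{20}
\end{array}
\]
If $q$ divides $\Phi_a(z)$ and $\Phi_b(z)$ with $a<b$, then $b/a$ is a power of $q$. So $p=3$, and only two possibilities remain.

Suppose that $S={}^3D_4(r)$ and $q\mid\Phi_3(z)$. Take $h$ of order $q$ in the subgroup $\SL_3^\epsilon(r)\leq G_2(r)\leq S$. Its eigenvalues $\zeta,\zeta^z,\zeta^{z^2}$ are distinct and different from $1$. The values of the roots of $D_4$ at $h$ are these eigenvalues, their inverses, and the quotients of two distinct ones. So $\bC_\bG^\circ(h)$ is a torus. It cannot contain both $\bT_e$ and $\bT_{3e}$, a contradiction.

Suppose that $S=E_7(r)$ and $q\mid z-1$. Take $h=\alpha^\vee(\zeta)\in\bT_e^F$, where $\alpha$ is a root and $\zeta$ has order $q$. Then $\bC_\bG^\circ(h)$ has type $D_6T_1$. Its order polynomial is not divisible by $\Phi_{3e}^3$, again a contradiction.

\smallskip
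\emph{Case III: $S=E_8(r)$ and $\pi=\{3,5\}$.}
Here $A=S\langle\varphi\rangle$, where $\varphi$ is a standard field automorphism of order $k$ prime to $15$. We have $r=s^k$ and $\bC_S(\varphi)=E_8(s)$.

We claim that $\varphi$ is $t$-central for both $t\in\pi$. All degrees of the Weyl group are even and $t\nmid k$. So $|E_8(r)|_t=|E_8(s)|_t$, provided that $r^2$ and $s^2$ have the same order modulo $t$. This condition can fail only if $t=5$, $k$ is even and $s\equiv\pm2\pmod5$.

In that situation $5\mid r^2-1$. So a root subgroup $\SL_2(r)$ contains an element $g$ conjugate in $\bG$ to $\alpha^\vee(\zeta)$, with $\zeta$ of order $5$. Now $g^\varphi$ is conjugate to $g^s$ in $\bG$, and it is conjugate to $g$ by Hypothesis \ref{hyp}. But $56$ roots take the value $\zeta$ at $g$, and only one does at $g^s$. This contradiction proves the claim.

Since the centralizer of a Sylow $\Phi_{e_t}$-torus is a torus, the Steinberg character $\St$ lies in $B_t(S)$ \cite{Hi10}. The action of $A$ on the top homology of the building affords an extension $\xi$ of $\St$. It is the usual alternating sum of the permutation characters on the classes of parabolic subgroups. Counting the fixed points of $\varphi$ gives $\xi(\varphi)=s^{120}$.

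Let $\lambda\in\Irr(A/S)$ be such that $\lambda\xi$ lies in $B_t(A)$. By Lemma \ref{crit}, $\lambda(\varphi)s^{120}\equiv r^{120}$ modulo a maximal ideal containing $t$. As $s^{120}\equiv1\pmod t$ and $\lambda$ has order prime to $t$, we get $\lambda=1$. Hence $\xi\in\cI_0(A)$.
\end{proof}

\subsection{Alternating Groups}

Conjecture A for these groups is due to Bartelt \cite[Corollary B]{Ba}. Corollary \ref{key} gives a short proof.

\begin{prop}\label{alt}
Assume Hypothesis \ref{hyp} with $S=\alt_n$. Then $\cI_0(A)\neq\{1_A\}$.
\end{prop}

\begin{proof}
We may assume that $q$ is odd. Write $n=\sum a_iq^i$ with $0\leq a_i<q$, and let $h\in S$ have $a_i$ cycles of length $q^i$ for each $i$. Then $h$ fixes fewer than $n/2$ points. If $p$ is odd, a $p$-central $q$-element commutes with $\lfloor n/p\rfloor$ disjoint $p$-cycles, so it fixes more than $n/2$ points. If $p=2$, then $\bC_S(P)\leq P$. In either case $h$ is not $p$-central.

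Let $\chi\in\cI(A)$ be given by Corollary \ref{key}. By Lemma \ref{AD}, $\chi_S$ is irreducible. Let $\chi^\lambda\in\Irr(\sym_n)$ lie over it. Then $\chi^\lambda(h)$ equals $\chi(h)$, $2\chi(h)$ or $\pm1$ \cite[Section 2.5]{JK}, so it is nonzero. We now argue as in \cite{MNO}. By the Murnaghan--Nakayama rule, $\lambda$ has $q^i$-weight $\lfloor n/q^i\rfloor$ for all $i$. So $q\nmid\chi^\lambda(1)$ by the hook formula, and $\chi\in\cI_0(A)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Combine Theorem \ref{NRS} with Lemma \ref{ree} and Propositions \ref{classical}, \ref{exceptional} and \ref{alt}.
\end{proof}

\begin{proof}[Proof of Corollary E]
Both parts are clear if $\cI_0(G)\neq\{1_G\}$. Otherwise $G$ has a nilpotent Hall $\pi$-subgroup, by Theorem C. Theorem \ref{known}(c), applied to both orderings of the primes, then gives $\cI(G)=\cI_0(G)$. This proves (a). It also shows that the members of $\cX_p(G)$ have $\pi'$-degree, so (b) follows from Lemma \ref{count}.
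\end{proof}

\section{The proof of Conjecture B}\label{sec:B}

We follow the outline of \cite[Section 2]{NRS2}, where commuting Sylow subgroups are supplied by \cite[Conjecture C]{NRS1}. Lemma \ref{frattini} and Proposition \ref{simpleB} remove the need for them. As there, we use \cite[Lemma 4.3]{Mu}.

\begin{lem}[Murai]\label{murai}
Let $M\lhd G$ and $P\in\Syl_p(G)$. If $\theta\in\cX_p(M)$ extends to $PM$, then some member of $\cX_p(G)$ lies over $\theta$.
\end{lem}

\begin{lem}\label{frattini}
Let $M$ be a normal $p$-subgroup of $G$ that lies in the kernel of every member of $\cX_p(G)$. Then $\cX_p(G)=\cX_p(G/M)$.
\end{lem}

\begin{proof}
Let $P\in\Syl_p(G)$. By Lemma \ref{murai}, every linear character of $P$ is trivial on $M$. So $M\leq P'\leq\Phi(P)$.

Let $\chi\in\cX_p(G)$, and let $gM$ be a $p'$-element of $G/M$ centralizing $P/M$. We may take $g$ to be a $p'$-element. Then $g$ normalizes $P$ and acts trivially on $P/\Phi(P)$, so it centralizes $P$. By Lemma \ref{crit} in $G$, we have $\chi(g)\equiv\chi(1)\pmod{\mathfrak p}$. By the same lemma in $G/M$, we conclude that $\chi\in\cX_p(G/M)$.
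\end{proof}

\begin{prop}\label{simpleB}
Let $S$ be a nonabelian simple group of order divisible by $p$ or $q$. Then, possibly after interchanging $p$ and $q$, some $\alpha\in\cX_p(S)\setminus\cX_q(S)$ is invariant under a Sylow $p$-subgroup of $\Aut(S)$.
\end{prop}

\begin{proof}
By Lemma \ref{count}, we may assume that $pq$ divides $|S|$.

\smallskip
\emph{Case I: $S=\alt_n$ with $n\geq9$.}
Assume that $p<q$, and let $u$ be the largest power of $p$ with $u\leq n$. Then $u\geq5$, and $u\geq8$ if $q=3$. The partition $(n-u)$ has $\beta$-set $\{n-u,-1,-2,\ldots\}$. For $1\leq i\leq u$ with $i\neq2u-n$, let $\lambda_i$ be the partition of $n$ obtained by replacing $-i$ with $u-i$.

Each $\lambda_i$ has the same $u$-core as $(n)$. By the hook formula and Nakayama's rule, $\chi^{\lambda_i}\in\cX_p(\sym_n)$. Since $q\nmid u$, the $q$-abacus shows that different residues of $i$ modulo $q$ give different $q$-cores. At least three residues occur. So some $\chi^{\lambda_i}$ lies neither in the principal $q$-block nor in the $q$-block of the sign character.

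Any $\alpha\in\Irr(S)$ under this character lies in $\cX_p(S)\setminus\cX_q(S)$. If $p=2$, then $\chi^{\lambda_i}(1)$ is odd, so $\alpha$ is $\sym_n$-invariant. If $p$ is odd, invariance is automatic.

\smallskip
\emph{Case II: $S$ is sporadic, the Tits group, or $\alt_n$ with $n\leq8$.}
By \cite[Theorems E and 2.1]{NRS2}, we have $\cX_p(S)\neq\cX_q(S)$. As $\Out(S)$ is a $2$-group, we may assume that $q=2$ and $\Out(S)\neq1$.

By \cite{GMV19}, $B_p(S)$ contains an irreducible character of even degree unless $(S,p)=(M_{22},7)$. If the Sylow $p$-subgroups are abelian, it lies in $\cX_p(S)\setminus\cX_2(S)$, and we are done.

The remaining pairs $(S,p)$ are listed below. For each we give the degree of a real, $\Aut(S)$-invariant irreducible character whose degree is odd and divisible by $p$ \cite{Atlas}.
\[
\begin{array}{c|c|c||c|c|c}
S&p&\text{degree}&S&p&\text{degree}\\ \hline
M_{12}&3&45&Suz&3&10725\\
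M_{22}&7&21&O'N&7&58653\\
J_2&3&63&Fi_{22}&3&429\\
J_3&3&1215&Fi_{24}'&3,\,7&57477\\
HS&5&175&HN&3,\,5&9405\\
McL&3,\,5&231,\ 9625&{}^2F_4(2)'&3&675\\
He&3,\,7&1275,\ 20825&&&
\end{array}
\]
A real character of odd degree has the trivial $2$-Brauer character as a constituent, by \cite[Theorem 2.30]{Na}. So these characters lie in $\cX_2(S)\setminus\cX_p(S)$.

\smallskip
In the remaining cases $S=G/\bZ(G)$, where $G$ is a group of Lie type of simply connected type in characteristic $\ell$. Write $\Aut(S)=\wS\rtimes D$, where $D$ consists of field and graph automorphisms. The group $D$ also acts on the dual group $G^*$ and on $S^*=[G^*,G^*]$. We have $|S^*|=|S|$ and $|G^*:S^*|=|\wS:S|=|\bZ(G)|$.

For semisimple $s\in S^*$, let $\Omega_s$ be the set of semisimple characters in the Lusztig series $\cE(G,s)$. We use the following standard facts; see \cite[Section 2.6]{GM} and the proof of \cite[Lemma 3.5]{NRS1}.
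\begin{itemize}
\item The members of $\Omega_s$ are trivial on $\bZ(G)$ and have degree $|G^*:\bC_{G^*}(s)|_{\ell'}$.
\item They form a single $\wS$-orbit, and every prime divisor of $|\Omega_s|$ divides the order of $s$.
\item The stabilizer of $s$ in $D$ stabilizes $\Omega_s$.
\item If $s$ is a $p$-element, then $\Omega_s\subseteq\Irr(B_p(G))$ \cite{Hi90}.
\item If $q\neq\ell$ and $s$ is not a $q$-element, then $\Omega_s$ does not meet $B_q(G)$ \cite[Theorem 9.12]{CE04}.
\end{itemize}

\smallskip
\emph{Case III: $\ell\notin\pi$ and one of the primes, say $p$, does not divide $|\bZ(G)|$.}
We argue as in \cite[Theorem 2.1]{NRS2}. Let $D_p\in\Syl_p(D)$, and let $R$ be a Sylow $p$-subgroup of $S^*\rtimes D_p$ containing $D_p$. Choose $1\neq s\in\bZ(R)\cap S^*$. Then $|\Omega_s|$ is a power of $p$ dividing $|\bZ(G)|$, so $\Omega_s=\{\alpha\}$. The character $\alpha$ is $\wS D_p$-invariant and lies in $\cX_p(S)\setminus\cX_q(S)$.

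\smallskip
\emph{Case IV: $pq$ divides $|\bZ(G)|$.}
Then $G=\SL_n^\epsilon(r)$, and $pq$ divides both $n$ and $z-1$, where $z=\epsilon r$. All unipotent characters are $\Aut(S)$-invariant and lie in both principal blocks (see \cite{FS} and \cite[Theorem 21.14]{CE04}). The one labelled by $(n-k,1^k)$ has degree
\[
\pm z^{k(k+1)/2}\prod_{i=1}^k\frac{z^{n-i}-1}{z^i-1}.
\]
For $t\in\pi$, the $t$-part of $z^i-1$ is a strictly increasing function of the $t$-part of $i$. Let $k(t)$ be the lowest nonzero term $at^b$ in the $t$-adic expansion of $n$. Then $(n-i)_t=i_t$ for $1\leq i<k(t)$, while $(n-i)_t>i_t$ if $i=k(t)<n$.

The largest prime factor of $k(t)$ is $t$, so we may assume that $k(q)<k(p)$. For $k=k(q)$, the degree above is prime to $p$ and divisible by $q$.

\smallskip
\emph{Case V: $p=\ell$.}
Then $\cX_p(S)$ contains all irreducible characters of $p'$-degree, as $\St$ is the only one outside $B_p(S)$. If the ambient algebraic group has rank at most $2$, then $\St$ lies in $B_q(S)$ \cite{Hi10}. It is then an invariant member of $\cX_q(S)\setminus\cX_p(S)$.

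Otherwise $\bC_{G^*}(D)$ is a nonsolvable group of Lie type over the prime field, so $\bC_{S^*}(D)$ is nonsolvable. By Burnside's theorem, it contains an element $s$ whose order is a prime not in $\pi$. Then $\Omega_s\subseteq\cX_p(S)\setminus\cX_q(S)$ is $\Aut(S)$-stable. Its size divides $|\bZ(G)|$, which is prime to $p$. So a Sylow $p$-subgroup of $\Aut(S)$ fixes one of its members.
\end{proof}

\begin{proof}[Proof of Theorem D]
By Lemma \ref{count}, if $\cX_p(G)=\cX_q(G)$, then $p$ divides $|G|$ if and only if $q$ does. Let $G$ be a counterexample of minimal order, and let $M$ be a minimal normal subgroup of $G$.

If $M$ is a $\pi'$-group, then $G/M$ is a smaller counterexample. Suppose that $M$ is a $p$-group. Then $\cX_p(G)=\cX_q(G)=\cX_q(G/M)$, and this set equals $\cX_p(G/M)$ by Lemma \ref{frattini}. As $q$ divides $|G/M|$, the group $G/M$ is again a counterexample. By symmetry, $M$ is not a $q$-group.

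Hence $M$ is a direct product of copies of a nonabelian simple group $S$ of order divisible by $p$ or $q$. Label the primes and choose $\alpha$ as in Proposition \ref{simpleB}, and let $P\in\Syl_p(G)$. In each $P$-orbit of simple factors choose one factor $S_i$, and an $\Aut(S_i)$-conjugate of $\alpha$ fixed by $\mathbf N_P(S_i)$. Transport these characters along the orbits and take their product. We obtain a $P$-invariant $\theta\in\cX_p(M)\setminus\cX_q(M)$.

Since $M$ is perfect and $\theta(1)$ is prime to $p$, the character $\theta$ extends to $PM$ \cite[Corollary 8.16]{Is}. By Lemma \ref{murai}, it lies under a member of $\cX_p(G)=\cX_q(G)$. Thus $\theta\in\cX_q(M)$, which is a contradiction.
\end{proof}

\end{document}
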